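\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mtr}{\mathbf{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Bord}{\mathbf{Bord}}
\newcommand{\Vect}{\mathbf{Vect}}
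\newcommand{\sVect}{\mathbf{sVect}}
\newcommand{\ol}{\overline}
\newcommand{\ot}{\otimes}
\newcommand{\bsum}{\mathbin{\natural}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{im}

\title{Classification of non-semisimple 3d TFTs with free boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider three-dimensional topological field theories with free boundary, defined on bordisms which carry a boundary line in each connected component. We assume only that the boundary connected sum of two non-zero states is non-zero. In characteristic zero, we prove that every such theory is the non-semisimple state-sum theory of Runkel and Wang for a spherical finite tensor category. The category may have to be enriched in super vector spaces, unless a certain $2$-torsion class vanishes.

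The field theory is not assumed to be extended, and no category is part of the input. The abelian structure, the finiteness, the modified trace and the chromatic maps are all derived from the gluing axiom.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A spherical fusion category defines a three-dimensional topological field theory (TFT) with a boundary condition \cite{TV92,BW96}. Conversely, one expects a TFT with a boundary condition to be the state sum built from its boundary lines, see for example \cite{BGK17}. Freed and Teleman proved a theorem of this kind for fully extended theories \cite{FT21}, and once-extended theories are classified in \cite{BDSV15,Lim26}. In these results a category is part of the data of the theory, and the axioms force it to be semisimple. How to recover a modular category from its non-extended TFT is discussed in \cite{DGP26}.

Non-semisimple categories become available when bordisms are required to contain a line. This is the mechanism behind the surgery theories of \cite{DGGPR22} and the skein theories of \cite{CGPV23}, whose closed invariants are compared in \cite{BCG26}. Runkel and Wang \cite{RW26} constructed the version with free boundary from an arbitrary spherical finite tensor category. All of these works start from a category. As far as we know, it has been open whether the categories they use are forced by the topology, or whether there are other theories of the same type.

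\medskip

In this paper we prove the converse to the construction of \cite{RW26}. Let $\Bord$ be the category of surfaces with marked points on the boundary, and of bordisms with oriented lines on the free boundary. Each connected component must carry a marked point or a line, respectively. There are no labels and no coupons. A TFT is a symmetric monoidal functor $\cV\colon\Bord\to\Vect_\kk$. We call it \emph{simple} if it is non-zero and the boundary connected sum of non-zero states is non-zero. Colouring all lines by a projective object $P$ of a spherical finite tensor category $\cC$ turns the Runkel--Wang theory into a simple TFT $\cV_{\cC,P}$. Our main result is:

\begin{thm}[Theorem \ref{thm:main}]
A TFT $\cV$ is simple if and only if it is the state-sum theory of a spherical finite tensor supercategory $\cC$ with a non-zero modified trace and a non-zero projective object $P$.

A simple TFT determines a finite abelian group $A$ and a class $\varepsilon\in\Ext(A,\bZ/2)$. If $\varepsilon=0$, then $\cC$ can be chosen to be an ordinary spherical finite tensor category, and $\cV\cong\cV_{\cC,P}$.
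\end{thm}

In particular, if $\varepsilon=0$ then $\cV$ extends to the whole non-compact open-closed bordism category of \cite{RW26}, including closed surfaces.

The proof has two main steps. Gluing surfaces along a finite set $J$ of intervals defines a linear category $\cP_J$ whose morphisms are states of $\cV$. It has a tensor product, but at first no unit, no kernels and no bound on the number of indecomposable objects. The first step is:

\begin{thm}[Theorem \ref{thm:finite}]
If $\cV$ is simple, then $\cP_J$ is the projective ideal of a finite tensor category.
\end{thm}

The key point is to use the braiding of the bulk, although $\cP_J$ itself is not braided. A chain of $k$ subobjects forces $k!$ braids to act linearly independently, whereas the gluing axiom shows that the relevant state spaces grow at most exponentially.

The category obtained from one interval is in general too small. For example, if $\cC$ is the category of vector spaces graded by a finite abelian group and $P=\one$, then it is just $\Vect_\kk$. The second step constructs the missing lines. We attach $2$-handles along closed curves and insert on their co-cores certain operators, which may be nilpotent. After a suitable normalisation, two such curves can be reconnected. This allows us to extend $\cV$ to a TFT in which the curves are new types of lines (Proposition \ref{prop:extension}). In the extended theory a $2$-handle is a linear combination of graphs, and this combination is the chromatic map.

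Two of the algebraic ideas are taken from elsewhere. Playing $k!$ braids against exponential growth is the method of Etingof and Penneys \cite{EP24}, see also \cite{McR26}. The Perron--Frobenius argument in Proposition \ref{prop:algebra} is of a type used in \cite{Skr07,KMMZ19}, and that proposition is a variant of Stroi\'nski's characterisation of finite tensor categories \cite{Str24}.

We leave three questions open. We do not know whether $\varepsilon$ can be non-zero. We do not prove that every spherical finite tensor supercategory has a state-sum theory; for ordinary categories this is the main theorem of \cite{RW26}. Finally, we do not treat positive characteristic, as Lemmas \ref{lem:rank} and \ref{lem:complete} read off dimensions from traces.

\medskip

Section \ref{sec:setup} contains the definitions and the statement of the classification. In Section \ref{sec:finite} we construct finite tensor categories from surfaces, and in Section \ref{sec:lines} we adjoin the missing lines. The proof of the classification is completed in Section \ref{sec:class}.

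\medskip

\noindent\textbf{Conventions.}
The field $\kk$ is algebraically closed of characteristic zero. Manifolds are compact and oriented. Finite tensor categories are as in \cite{EGNO}, so the unit is simple. Such a category is spherical if it is pivotal and unimodular and has a non-zero two-sided modified trace on its projective ideal. Presheaves are $\kk$-linear and take finite-dimensional values.

\section{Field theories with free boundary}\label{sec:setup}

\subsection{Marked bordisms}

A \emph{marked surface} is a surface $\Sigma$ with finitely many signed points on $\partial\Sigma$, at least one in each connected component of $\Sigma$. Boundary circles without marked points are allowed, and so is $\Sigma=\emptyset$. We write $\ol\Sigma$ for $\Sigma$ with the orientation and the signs reversed.

A \emph{marked bordism} $\Sigma\to\Sigma'$ is a $3$-manifold $M$ with corners. Its boundary is the union of the gluing boundary $\ol\Sigma\sqcup\Sigma'$ and the \emph{free boundary}. The free boundary carries a properly embedded oriented $1$-manifold, whose end points are the marked points and which meets each connected component of $M$. We call these lines and points \emph{blue}. Marked surfaces and diffeomorphism classes of marked bordisms form a symmetric monoidal category $\Bord$.

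A \emph{TFT} is a symmetric monoidal functor $\cV\colon\Bord\to\Vect_\kk$. We denote its value on a bordism $M\colon\emptyset\to\emptyset$ by $\tau(M)$. The category $\Bord$ is rigid. Hence $\cV(\Sigma)$ is finite-dimensional, its dual is $\cV(\ol\Sigma)$, and the trace of $\cV(M)$ for $M\colon\Sigma\to\Sigma$ is the value of $\tau$ on the closure of $M$.

We often allow a bordism to have an additional incoming surface $\Sigma_0$ on which a state $v\in\cV(\Sigma_0)$ is \emph{inserted}. It is called \emph{closed} if it has no other gluing boundary, and then $\tau$ is defined for it. A \emph{slice} is a marked surface along which a bordism decomposes as a composite.

Three operations will be used throughout.

\begin{itemize}
\item \emph{Strips.} Let $\Sigma'$ arise from $\Sigma$ by attaching a strip along two intervals in $\partial\Sigma$ which avoid the marked points. Then $\Sigma'\times[0,1]$ is a bordism $\Sigma\to\Sigma'$, in which the bottom copy of the strip is free boundary. If the strip joins two connected surfaces, we denote the image of $v\ot w$ by $v\bsum w$ and call it the \emph{boundary connected sum}.
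\item \emph{Cups.} A half-ball around a segment of a blue line defines a state $\mathrm{cup}$ on the disc with two marked points.
\item \emph{Tubing.} Let $F$ be a properly embedded surface in a bordism, and choose a path through the interior from $F$ to a blue line. Pushing $F$ along the path until it meets the free boundary adds to $F$ a boundary circle with two marked points. In this way unmarked surfaces can be turned into marked ones.
\end{itemize}

\begin{definition}\label{def:simple}
A TFT $\cV$ is \emph{simple} if $\cV(\Sigma)\ne0$ for some $\Sigma\neq\emptyset$, and every boundary connected sum $v\bsum w$ of non-zero states on connected surfaces is non-zero.
\end{definition}

The first condition is equivalent to $\mathrm{cup}\neq0$, since each non-empty cylinder contains a cup. The second excludes, for example, direct sums of theories.

\subsection{The state-sum theory}\label{sec:RW}

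Let $\cC$ be a spherical finite tensor category with a non-zero modified trace $\mtr$. A \emph{projective graph} on a surface is a $\cC$-coloured graph with coupons, all of whose edges are coloured by projective objects. For projective $X$, let $\alpha_i\in\cC(X,\one)$ and $\alpha^i\in\cC(\one,X)$ be dual bases with respect to $\mtr$, and put $\Lambda_X=\sum_i\alpha^i\circ\alpha_i$. Let $G$ be a projective generator and $Y$ a projective object. A morphism $c\in\End(Y\ot G)$ is \emph{chromatic} if
\begin{equation}\label{eq:chromatic}
(\id_Y\ot\widetilde{\mathrm{ev}}_G\ot\id_X)\circ(c\ot\Lambda_{G^*\ot X})\circ(\id_Y\ot\mathrm{coev}_G\ot\id_X)=\id_{Y\ot X}
\end{equation}
for all $X$. By naturality it suffices to require this for projective $X$.

Let $M$ be a connected $3$-manifold with a non-empty projective graph $\Gamma\subset\partial M$. The invariant $\tau_\cC(M,\Gamma)$ of \cite[Def.\,4.7, Thm.\,4.8]{RW26} is computed as follows. A cell decomposition and a spanning tree present $M$ as a handlebody with $2$-handles attached away from $\Gamma$. Then one applies three rules, multiplicatively over connected components.
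\begin{enumerate}
\item[(R1)] Replace each $2$-handle by a $G$-coloured loop along its attaching curve, tied to a neighbouring edge by a chromatic map.
\item[(R2)] Cut the handlebody into balls along discs. If the edges crossing a disc have tensor product $X$, end them in coupons $\alpha_i$ and $\alpha^i$ and sum over $i$.
\item[(R3)] Evaluate a ball by cutting open one edge and applying $\mtr$.
\end{enumerate}

The invariant $\tau_\cC$ extends to a symmetric monoidal functor $\cV_\cC$ on non-compact open-closed bordisms \cite[Thm.\,5.10]{RW26}. Its state spaces are spanned by \emph{collars}, that is, by cylinders $\Sigma\times[0,1]\colon\emptyset\to\Sigma$ with a graph on the free side \cite[Props.\,5.8 and 5.9]{RW26}. Projective graphs suffice, as one sees by running a projective strand along each edge. Colouring the blue lines by a projective object $P\neq0$ restricts $\cV_\cC$ to a TFT $\cV_{\cC,P}$ on $\Bord$. Since $\ol\Sigma$ is dual to $\Sigma$, this TFT is characterised up to isomorphism by the following property.

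\begin{definition}\label{def:state-sum}
A TFT $\cV$ is the \emph{state-sum theory} of $(\cC,\mtr,P)$ if projective graphs on each $\Sigma$ define states which span $\cV(\Sigma)$, compatibly with disjoint unions, and if the matrix elements of all bordisms between such states are given by (R1)--(R3).
\end{definition}

By a \emph{spherical finite tensor supercategory} we mean a pivotal category enriched in super vector spaces, such that the even morphisms form a spherical finite tensor category once parity shifts of objects have been adjoined. Ordinary spherical finite tensor categories are examples. Definition \ref{def:state-sum} applies to supercategories as well. In that case $\mtr$ and $c$ are even, and coupons are reordered according to the Koszul sign rule.

\begin{prop}\label{prop:easy}
A state-sum theory is simple.
\end{prop}

\begin{proof}
The trace $\mtr$ is non-degenerate and $P\ne0$, so $\mathrm{cup}\neq0$. Let $v_1,v_2$ be non-zero states on connected surfaces $\Sigma_1,\Sigma_2$. Choose projective graphs $u_j$ on $\ol\Sigma_j$ with $\langle u_j,v_j\rangle\ne0$. Let $Y_j$ be the colour of an edge of $u_j$ bordering the region where the strip is attached.

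Let $\pi\colon P_\one\to\one$ be the projective cover. Insert on the chosen edge a section $Y_j\to Y_j\ot P_\one$ of $\id\ot\pi$. Join the two new edges across the strip by an isomorphism $P_\one\cong P_\one^*$, which exists by unimodularity. This gives a graph $u$ on $\ol\Sigma_1\bsum\ol\Sigma_2$. Now compute $\langle u,v_1\bsum v_2\rangle$ by applying (R2) to the disc across the strip. Since $\cC(P_\one,\one)=\kk\pi$, both new edges end in a non-zero multiple of $\pi$. The result is a non-zero multiple of $\langle u_1,v_1\rangle\langle u_2,v_2\rangle$.
\end{proof}

\subsection{The classification}

\begin{thm}\label{thm:main}
Let $\cV\colon\Bord\to\Vect_\kk$ be a TFT.
\begin{enumerate}
\item $\cV$ is simple if and only if it is the state-sum theory of a triple $(\cC,\mtr,P)$, where $\cC$ is a spherical finite tensor supercategory, $\mtr$ is a non-zero modified trace and $P$ is a non-zero projective object.
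\item A simple TFT determines a finite abelian group $A$ and a class $\varepsilon\in\Ext(A,\bZ/2)$. If $\varepsilon=0$, for instance if $|A|$ is odd, then $\cV\cong\cV_{\cC,P}$ for an ordinary spherical finite tensor category $\cC$.
\end{enumerate}
\end{thm}

The pair $(A,\varepsilon)$ is defined at the end of Section \ref{sec:lines}, and the proof is completed in Section \ref{sec:proof}. From now on, $\cV$ is a simple TFT.

\section{Finite tensor categories from surfaces}\label{sec:finite}

\subsection{Categories associated with 1-manifolds}

Let $Y$ be either a circle or a non-empty finite set $J$ of intervals, which we call \emph{legs}. A \emph{$Y$-surface} is a marked surface $Q$ with an embedding $Y\to\partial Q$ which avoids the marked points and meets each connected component. Components disjoint from $Y$ would only contribute tensor factors, and we suppress them when they occur. Reflecting each component of $Y$, we regard $\ol Q$ as a $Y$-surface too. Put
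\[
\Hom(Q,Q')=\cV(\ol Q\cup_YQ')\,.
\]
Composition is given by the bordism $(\ol Q\cup Q')\sqcup(\ol{Q'}\cup Q'')\to\ol Q\cup Q''$ which joins $Q'$ to $\ol{Q'}$ by a cylinder. The identity is the cylinder $Q\times[0,1]$. Let $\cP_Y$ be the completion of this category under direct sums and summands. Its Hom-spaces are finite-dimensional, so it is a Krull--Schmidt category.

The cylinder, read as a bordism $\ol Q\cup Q\to\emptyset$, is a trace $\mtr$ on $\cP_Y$. The pairing $\mtr(g\circ f)$ is the duality pairing of $\cV$, so it gives natural isomorphisms
\begin{equation}\label{eq:CY}
\Hom(X,Z)\cong\Hom(Z,X)^*\,.
\end{equation}

Gluing to a pair of pants makes $\cP_{\bS^1}$ a braided monoidal category without unit, in the usual way. The tensor product of two morphisms between surfaces is the connected sum of the two states, taken in the interior by attaching a $1$-handle. On $\cP_J$ we obtain a tensor product by gluing, for each $j\in J$, the two $j$-th legs to a disc with three legs.

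A surface $R$ with legs $J$ defines a presheaf $h_R(Q)=\cV(\ol Q\cup R)$ on $\cP_J$, even if $R$ has no marked points. Two cases are important:
\[
\one=h_{\text{one disc for each leg}}\,,\qquad \fS=h_{\text{strip}}\quad(|J|=2)\,.
\]
Thus $\one(Q)=\cV(\ol Q)$. Moving a surface around the left end of each leg gives natural isomorphisms
\begin{equation}\label{eq:bend}
\Hom(X\ot Z,Z')\cong\Hom(Z,\ol X\ot Z')\,,\qquad\Hom(Z,X)\cong\one(\ol X\ot Z)\,,
\end{equation}
because in each case both sides are the state space of the same surface. The first commutes with tensoring on the right. The mirror images of \eqref{eq:bend} hold as well.

\subsection{Simplicity of the unit}

\begin{lemma}\label{lem:unit}
\
\begin{enumerate}
\item The presheaf $\one$ on $\cP_J$ is simple.
\item Attaching a strip to a marked surface induces an injective map on states.
\item The interior connected sum of non-zero states on connected surfaces is non-zero.
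\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $u\in\one(Q)$ and $x\in\cV(Q')=\one(Q')^*$. Let $x\bsum_Ju\in\cV(Q'\cup\ol Q)$ be obtained from $x\ot u$ by attaching one strip for each leg. For $f\in\Hom(Q',Q)$ we have $\langle u\circ f,x\rangle=\langle f,x\bsum_Ju\rangle$. Hence
\begin{equation}\label{eq:ann}
x\text{ annihilates the subpresheaf generated by }u\quad\Longleftrightarrow\quad x\bsum_Ju=0\,.
\end{equation}
If $|J|=1$, then $Q$ and $Q'$ are connected, so $\one$ is simple by Definition \ref{def:simple}. By Burnside's theorem, $\Hom(Q',Q)\to\Hom_\kk(\one(Q),\one(Q'))$ is then surjective. Its transpose is the boundary connected sum, which is therefore injective on the whole tensor product $\cV(Q')\ot\cV(\ol Q)$.

For general $J$, call a $J$-surface \emph{split} if each component has one leg. If $Q$ or $Q'$ is split, then $\bsum_J$ is an iterated boundary connected sum, so it is injective. Let $M\subset\one$ be a non-zero subpresheaf. By \eqref{eq:ann} with $Q'$ split, $M$ agrees with $\one$ on split surfaces. In particular, it contains a product of cups. By \eqref{eq:ann} with $Q$ split, $M=\one$.

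(2) Attaching a strip is a morphism of presheaves $\one\to\fS$. It is non-zero on split surfaces, so it is injective by (1).

(3) Cutting the interior connected sum along an arc through its neck is a bordism. It sends the interior connected sum of $v$ and $w$ to $v\bsum w$.
\end{proof}

\subsection{Finiteness}

\begin{lemma}\label{lem:rank}
The matrix $(\dim\Hom(X,Z))_{X,Z\in\cP_Y}$ has finite rank.
\end{lemma}

\begin{proof}
By additivity we may assume that $X$ and $Z$ are the images of idempotents $e\in\End(Q)$ and $e'\in\End(Q')$ on surfaces. Then $\dim\Hom(X,Z)$ is the trace of $f\mapsto e'fe$ on $\cV(\ol Q\cup Q')$. This trace is the value of $\tau$ on $(\ol Q\cup Q')\times\bS^1$ with the states $e$ and $e'$ inserted. The surface $F=Y\times\bS^1$ divides this manifold into a part $N$ which depends only on $(Q,e)$ and a part $N'$ which depends only on $(Q',e')$.

Tube each component of $F$ to a blue line of $N$. The result is a slice $F^\circ$, whose diffeomorphism type depends only on $Y$. One side of $F^\circ$ is $N$ with the tubes removed. The other side is $N'$ with standard tubes attached, which does not depend on $N$. So $\dim\Hom(X,Z)$ is the pairing of a vector in $\cV(F^\circ)$ depending on $X$ with a covector depending on $Z$. As $\kk$ has characteristic zero, the integer matrix has rank at most $\dim\cV(F^\circ)$.
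\end{proof}

\begin{cor}\label{cor:growth}
For each $\bS^1$-surface $B$ there is a constant $C$ with $\dim\End(B^{\ot k})\le C^k$ for all $k\geq1$.
\end{cor}

\begin{proof}
Put $d_k=\dim\End(B^{\ot k})$. The underlying surface is the connected sum of $k$ copies of $B$ and $k$ copies of $\ol B$, each closed off by a disc. Therefore
\[
d_{k+l}=\dim\Hom\big((B\ot\ol B)^{\ot k},(B\ot\ol B)^{\ot l}\big)\,.
\]
By Lemma \ref{lem:rank} the rows of the matrix $(d_{k+l})_{k,l\ge1}$ are linearly dependent. So the sequence $d_k$ satisfies a linear recurrence with constant coefficients.
\end{proof}

\begin{prop}\label{prop:length}
Each representable presheaf on $\cP_J$ has finite length, and $\cP_J$ has finitely many indecomposable objects up to isomorphism.
\end{prop}

\begin{proof}
Gluing the legs to one boundary circle of an annulus defines a functor $I\colon\cP_J\to\cP_{\bS^1}$. The surface $\ol{I(Q)}\cup I(Q')$ is an annulus with $\ol Q$ attached on one side and $Q'$ on the other. It arises from $\ol Q\cup Q'$ by attaching $|J|$ strips between consecutive legs, and this is how $I$ acts on morphisms. By Lemma \ref{lem:unit}\,(2), $I$ is faithful.

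Let $M_0\subsetneq\dots\subsetneq M_k$ be subpresheaves of $\Hom(-,Q)$. Choose surfaces $Z_j$ and elements $a_j\in M_j(Z_j)\setminus M_{j-1}(Z_j)$. By \eqref{eq:CY} there is $b_j\colon Q\to Z_j$ such that $\mtr(b_j\circ-)$ vanishes on $M_{j-1}(Z_j)$ but not on $a_j$. If $i<j$, then $\mtr(b_ja_if)=0$ for all $f\colon Z_j\to Z_i$. Thus
\begin{equation}\label{eq:triangular}
b_ja_j\neq0\,,\qquad b_ja_i=0\quad\text{for }i<j\,.
\end{equation}

For each permutation $\sigma\in S_k$ choose a braid $\beta_\sigma$ which moves the $i$-th strand to position $\sigma(i)$. We claim that these braids are linearly independent in $\End(I(Q)^{\ot k})$. For $\rho\in S_k$, naturality of the braiding gives
\[
\Big(\bigotimes_jI(b_{\rho^{-1}(j)})\Big)\circ\beta_\sigma\circ\Big(\bigotimes_iI(a_i)\Big)=\beta_\sigma\circ\bigotimes_iI(b_{\rho^{-1}\sigma(i)}\,a_i)\,.
\]
By \eqref{eq:triangular} this vanishes unless $\rho^{-1}\sigma(i)\le i$ for all $i$, that is, unless $\sigma=\rho$. For $\sigma=\rho$ it is non-zero, by faithfulness of $I$ and Lemma \ref{lem:unit}\,(3). This proves the claim. Corollary \ref{cor:growth} now gives $k!\le C^k$, which bounds $k$.

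Each indecomposable $Z$ with $\Hom(Z,X)\ne0$ contributes its own composition factor to $\Hom(-,X)$. So the matrix $\dim\Hom(Z,X)$, indexed by indecomposables, has finitely many non-zero entries in each column. It is symmetric by \eqref{eq:CY}, and its diagonal is positive. If it were infinite, it would contain arbitrarily large invertible diagonal submatrices, contradicting Lemma \ref{lem:rank}.
\end{proof}

\subsection{Exactness and rigidity}

The next statement is purely algebraic. We use it twice, and we include a proof in the form we need; compare \cite{Str24}.

\begin{prop}\label{prop:algebra}
Let $\cP$ be an additive, idempotent complete $\kk$-linear category with finite-dimensional Hom-spaces and finitely many indecomposables. Suppose that $\cP$ has an associative tensor product, an involution $X\mapsto\ol X$ and a simple presheaf $\one$, with isomorphisms \eqref{eq:CY}, \eqref{eq:bend} and their mirror images as above. Then the category $\cA$ of presheaves on $\cP$ is a finite tensor category with unit $\one$ and projective ideal $\cP$.
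\end{prop}

\begin{proof}
The category $\cA$ is finite abelian, and its projective objects are those of $\cP$. They are injective by \eqref{eq:CY}. Extend the tensor product to $\cA$ by right exactness. For $X\in\cP$, \eqref{eq:bend} gives $X\ot M\cong M(\ol X\ot-)$ and $X\ot\one\cong X$, and likewise on the other side. So $\one$ is a unit and $X\ot-$ is exact. The functor $\ol X\ot-$ is a two-sided adjoint of $X\ot-$, compatibly with tensoring on the right, so $\ol X$ is a two-sided dual of $X$.

Let $X_1,\dots,X_n$ be the indecomposables of $\cP$, and let $G$ be their sum. We first show:
\begin{equation}\label{eq:summand}
\text{if }N\neq0\text{, then each }X_i\text{ is a direct summand of }G\ot N\,.
\end{equation}
Embed $N$ into some $Z\in\cP$. The corresponding morphism $\ol Z\ot N\to\one$ is non-zero, hence an epimorphism. So $X_i\ot\ol Z\ot N\to X_i$ is an epimorphism, and it splits. As $X_i\ot\ol Z$ is a sum of summands of $G$, this proves \eqref{eq:summand}.

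In particular, $G\ot-$ acts on the split Grothendieck group of $\cP$ by a matrix with positive entries. By the Perron--Frobenius theorem there are $\lambda>0$, numbers $r_i>0$ and an additive function $d$ with $d(X_i)>0$, such that
\[
d(G\ot X)=\lambda\,d(X)\,,\qquad\sum_ir_i[G\ot X_i]=\lambda\sum_ir_i[X_i]\,.
\]
Write $N\in\cA$ as $N'\oplus N''$, where $N'$ is projective and $N''$ has no projective summand, and put $p(N)=d(N')$. Then $p(G\ot N)=\lambda p(N)+p(G\ot N'')$. By \eqref{eq:summand}, we have $p(G\ot N)\ge\lambda p(N)$, with equality only if $N$ is projective. On the other hand, for each $M\in\cA$,
\[
\sum_ir_i\,p(G\ot X_i\ot M)=\lambda\sum_ir_i\,p(X_i\ot M)\,.
\]
Hence all $X_i\ot M$ are projective.

If $E$ is a short exact sequence, then $G\ot E$ therefore splits, and so $G\ot E\ot M$ is exact. Since $G\ot-$ is exact and faithful, $E\ot M$ is exact. By symmetry the tensor product is biexact. In an abelian category with biexact tensor product, the cokernel of a morphism $f$ between dualisable objects is dualisable, with dual $\ker f^*$; see \cite[Sec.\,2]{BEO23}. Thus $\cA$ is rigid.
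\end{proof}

Combining Lemma \ref{lem:unit} with Propositions \ref{prop:length} and \ref{prop:algebra}, we obtain:

\begin{thm}\label{thm:finite}
The category $\cA_J$ of presheaves on $\cP_J$ is a finite tensor category with projective ideal $\cP_J$.
\end{thm}

\begin{cor}\label{cor:block}
Disjoint union identifies the Deligne product $\cA_J\boxtimes\cA_K$ with a direct summand of the abelian category $\cA_{J\sqcup K}$. In particular, the product of two simple objects is simple in $\cA_{J\sqcup K}$. Moreover, $h_{R\sqcup R'}\cong h_R\boxtimes h_{R'}$ if each component of $R$ and $R'$ has a leg.
\end{cor}

\begin{proof}
Let $\cP'\subset\cP_{J\sqcup K}$ consist of the sums of summands of surfaces $Q\sqcup Q'$, where $Q$ is a $J$-surface and $Q'$ is a $K$-surface. It is closed under tensor products. Since $\cV$ is monoidal, the presheaves on $\cP'$ form the category $\cA_J\boxtimes\cA_K$.

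Fix $0\ne G\in\cP'$, and let $\cA'\subset\cA_{J\sqcup K}$ consist of all $M$ with $G\ot M\in\cP'$. It contains $\cP'$. It is closed under subquotients and extensions, because $G\ot-$ splits exact sequences. Each $M\in\cA'$ is a quotient of $\ol G\ot G\ot M\in\cP'$, so its projective cover lies in $\cP'$. Consequently, an indecomposable projective with a non-zero morphism to an object of $\cP'$ lies in $\cP'$. By \eqref{eq:CY} the same holds for morphisms in the other direction. So $\cA'$ is a direct summand, and $\cP'$ is its category of projectives.

Boundary connected sum with a cup at each leg embeds $h_{R\sqcup R'}$ into an object of $\cP'$, by Lemma \ref{lem:unit}\,(2). So $h_{R\sqcup R'}$ lies in $\cA'$. Its restriction to $\cP'$ is $h_R\boxtimes h_{R'}$.
\end{proof}

\section{Adjoining the missing lines}\label{sec:lines}

As a guide, in a state-sum theory one expects $\fS$ to be the coend $\int^XX^*\boxtimes X$, with one simple quotient $S^*\boxtimes S$ for each simple object $S$. We will construct a line from each simple quotient of $\fS$. For a presheaf $M$ we write $M[Q]=M(\ol Q)$, so that $h_R[Q]=\cV(Q\cup R)$.

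\subsection{Arc operators}

Let $\alpha$ be an oriented, properly embedded arc in a marked surface $\Sigma$, such that the cut surface $\Sigma_\alpha$ is again marked. Then $\Sigma_\alpha$ has two ordered legs, and $\cV(\Sigma)=\fS[\Sigma_\alpha]$. So an endomorphism $z$ of $\fS$ gives an operator $z_\alpha$ on $\cV(\Sigma)$, and a subobject $\fm\subset\fS$ gives a subspace $\fm_\alpha$.

\begin{lemma}\label{lem:band}
Let $N\colon\Sigma\to\Sigma'$ be a bordism, possibly with inserted states. Suppose that arcs $\alpha\subset\Sigma$ and $\alpha'\subset\Sigma'$ as above are the ends of a band $\alpha\times[0,1]\subset N$, whose sides lie in the free boundary and avoid the lines. Then $\cV(N)\circ z_\alpha=z_{\alpha'}\circ\cV(N)$ and $\cV(N)(\fm_\alpha)\subset\fm_{\alpha'}$.
\end{lemma}

\begin{proof}
Cut $N$ along the band. Regard $\ol{\Sigma_\alpha}$, $\Sigma'_{\alpha'}$ and the two copies of the band together as outgoing boundary. This gives a state $f\in\Hom(\Sigma_\alpha,\Sigma'_{\alpha'})$, and $\cV(N)=\fS[f]$.
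\end{proof}

In particular, consider the presheaf $\fS\boxtimes\fS$ of two strips, and the arc $\alpha$ across the first strip. By the lemma, $z_\alpha$ is an endomorphism and $\fm_\alpha$ is a subobject of this presheaf. By Corollary \ref{cor:block} they are $z\boxtimes1$ and $\fm\boxtimes\fS$.

\begin{lemma}\label{lem:z}
Let $T=\fS/\fm$ be a simple quotient. Then $\Hom(\fS,T)$ and $\Hom(T,\fS)$ are one-dimensional.
\end{lemma}

\begin{proof}
Take four legs $1,2,1',2'$, and let $\fD=\fS_{11'}\boxtimes\fS_{22'}$ be the presheaf of two strips joining $j$ to $j'$. We use the other partition $\{1,2\}\sqcup\{1',2'\}$ as well. For surfaces $Q'$ and $Q$ with these two sets of legs we have
\[
\fD(Q'\sqcup\ol Q)=\Hom(Q',Q)\,.
\]
By Corollary \ref{cor:block}, the formula $U(Q'\sqcup\ol Q)=\Hom_\kk(T(Q),T(Q'))$ defines a simple object $U$ in the direct summand belonging to this second partition. Morphisms $\fD\to U$ are natural endomorphisms of $T$. So $\Hom(\fD,U)$ is spanned by the map $\rho$ which gives the action of morphisms on $T$. Dualising by \eqref{eq:CY}, we see that $\Hom(U,\fD)$ is one-dimensional too.

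As a simple quotient of $\fD$, the object $U$ has the form $T_1\boxtimes T_2$ with respect to the partition $\{1,1'\}\sqcup\{2,2'\}$. It follows that $\Hom(\fS,T_1)$ and $\Hom(T_1,\fS)$ are one-dimensional, and that $\rho=\rho_1\boxtimes\rho_2$.

It remains to show $T_1\cong T$. The bordism for the action $\Hom(Q',Q)\ot\fS(Q)\to\fS(Q')$ contains the product $\ol{Q'}\times[0,1]$. Its side at the first leg is a band from the arc across the strip $11'$ to the arc across the outgoing strip. Orient the strip $11'$ accordingly. By Lemma \ref{lem:band}, elements of $\fm\boxtimes\fS$ map $\fS(Q)$ into $\fm(Q')$. So $\rho$ kills $\fm\boxtimes\fS$. Hence $\rho_1$ kills $\fm$, and $T_1\cong T$.
\end{proof}

Thus $\fS$ has finitely many maximal subobjects $\fm_1,\dots,\fm_r$. For each $i$ there is an endomorphism $z_i$ of $\fS$ with kernel $\fm_i$, and it is unique up to a scalar.

We now insert these operators in $3$-manifolds. Let $M$ be a closed bordism with inserted states, and let $\alpha$ be an oriented, properly embedded arc whose end points lie on the free boundary, away from the lines. Choose a path $\beta$ from $\alpha$ to a blue line, and let $N$ be a regular neighbourhood of $\alpha\cup\beta$. The frontier of $N$ is a pair of pants with two marked points on one circle. Up to isotopy there is a unique arc $a$ joining the other two circles, and we orient it parallel to $\alpha$. To \emph{insert $z$ along $\alpha$} means to remove $N$ and to insert the state $z_a\cV(N)$.

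\begin{lemma}\label{lem:insert}
The resulting value of $\tau$ does not depend on $\beta$. If $\alpha$ lies in a slice $\Sigma$ and $\Sigma_\alpha$ is marked, this value is obtained by applying $z_\alpha$ to $\cV(\Sigma)$. The same holds for insertions along several disjoint arcs.
\end{lemma}

\begin{proof}
Two paths $\beta,\beta'$ may be assumed disjoint. Let $N'$ be a larger neighbourhood of $\alpha\cup\beta\cup\beta'$, and let $a'$ be a parallel of $\alpha$ in its frontier. By Lemma \ref{lem:band}, both insertions amount to inserting $z_{a'}\cV(N')$. For the second claim, push $\alpha$ slightly to the incoming side of $\Sigma$, choose $\beta$ on that side, and apply Lemma \ref{lem:band} again. Several arcs are treated one at a time, with the other insertions regarded as states.
\end{proof}

\subsection{Green lines}

Let $\Bord^+$ be defined like $\Bord$, but allowing in addition \emph{green} points and lines of types $1,\dots,r$. Each connected component must still carry a blue point or line. A surface without green points is called \emph{blue}.

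Let $M$ be a closed bordism with green loops, and with states of $\cV$ inserted on blue surfaces. Attach a $2$-handle along each green loop. Orient its co-core from the right side of the loop to the left, and insert $z_i$ along it, where $i$ is the type of the loop. We denote the resulting number by $\tau^+(M)$. By Lemma \ref{lem:insert} it is a diffeomorphism invariant. It is multiplicative, and it obeys the gluing rule of $\cV$ along blue slices.

Let $Q$ be a surface with exactly four green points, all of type $i$, two positive and two negative. A \emph{filling} of $Q$ is a bordism $\emptyset\to Q$ with green lines and inserted states. Its two green arcs define one of the two matchings $\pi_1,\pi_2$ of the positive with the negative points.

\begin{lemma}\label{lem:reconnect}
The endomorphism $z_i$ can be normalised so that the following holds. For each such $Q$ and each filling $N$, there is a filling $\tilde N$ with the other matching such that $\tau^+(N'\circ N)=\tau^+(N'\circ\tilde N)$ for all $N'\colon Q\to\emptyset$.
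\end{lemma}

\begin{proof}
Write $z=z_i$, $\fm=\fm_i$, and replace the green points of $Q$ by legs. Let $\fS^j\cong\fS\boxtimes\fS$ be the presheaf of two strips which join the legs according to $\pi_j$. The arc across a strip is oriented from the right side of the green line to the left.

Let $N$ have matching $\pi_j$. Declaring bands around its green arcs to be outgoing boundary gives a state $n\in\fS^j[Q]$. Every state arises in this way, namely from the cylinder on which it is inserted. Similarly, if $N'$ has matching $\pi_l$, it gives a linear form $n'$ on $\fS^l[Q]$. By Lemma \ref{lem:insert},
\[
\tau^+(N'\circ N)=n'(\varphi_{lj}\,n)\,,\qquad\varphi_{jj}=z\boxtimes z\,,\qquad\varphi_{lj}=b\circ(z\boxtimes1)\quad(l\ne j)\,.
\]
Indeed, for $l=j$ there are two green loops through $Q$, and their $2$-handles are cylinders over the two strips. For $l\neq j$ there is one loop. Its $2$-handle is the product of a leg with a square, whose sides are alternately incoming and outgoing strips. This saddle defines $b\colon\fS^j\to\fS^l$.

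The saddle contains a band from each incoming strip to each outgoing strip. So Lemma \ref{lem:band} gives
\[
b\circ(z\boxtimes1)=(z\boxtimes1)\circ b=b\circ(1\boxtimes z)=(1\boxtimes z)\circ b\,.
\]
Thus each of the four morphisms $\varphi_{lj}$ kills $\fm\boxtimes\fS+\fS\boxtimes\fm$, and its image lies in $\im z\boxtimes\im z$. It therefore induces a morphism
\[
\ol\varphi_{lj}\colon(\fS/\fm\boxtimes\fS/\fm)^j\longrightarrow(\im z\boxtimes\im z)^l\,.
\]
Source and target are simple by Corollary \ref{cor:block}.

We claim that all $\ol\varphi_{lj}$ are non-zero. This is clear for $l=j$. For $l\ne j$, choose a state $y\in\fS[Q_0]$ with $zy\ne0$. Let $Q_1$ be a strip with two marked points on one side, and let $D\in\fS[Q_1]$ be the state on the annulus given by a $2$-handle with one blue arc. This $2$-handle cancels the saddle, so $b(zy\ot D)=zy\bsum\mathrm{cup}\neq0$.

So $\ol\varphi_{22}$ and $\ol\varphi_{21}\ol\varphi_{11}^{\,-1}\ol\varphi_{12}$ are isomorphisms between the same simple objects, and they are proportional. Replacing $z$ by $tz$ multiplies the first by $t^2$ and leaves the second unchanged. We normalise $z$ so that
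\begin{equation}\label{eq:normal}
\ol\varphi_{22}=\ol\varphi_{21}\,\ol\varphi_{11}^{\,-1}\,\ol\varphi_{12}\,.
\end{equation}
Given $n\in\fS^1[Q]$, choose $\tilde n\in\fS^2[Q]$ with $\varphi_{12}\tilde n=\varphi_{11}n$. Then \eqref{eq:normal} gives $\varphi_{22}\tilde n=\varphi_{21}n$, so $\tilde n$ defines the required filling. The condition \eqref{eq:normal} is symmetric in the two matchings.
\end{proof}

From now on the $z_i$ are normalised by \eqref{eq:normal}. This determines each of them up to sign.

\subsection{The extended theory}

The \emph{charge} of a surface in $\Bord^+$ is the vector in $\bZ^r$ which counts its green points of each type with signs.

\begin{prop}\label{prop:extension}
There is a symmetric monoidal functor $\cV^+\colon\Bord^+\to\sVect_\kk$ which extends $\cV$ and whose value on closed bordisms with inserted states is $\tau^+$. The charges of the surfaces with $\cV^+(\Sigma)\ne0$ form a subgroup $L\subset\bZ^r$. There is a homomorphism $\chi\colon L\to\bZ/2$ such that a surface of charge $q\in L$ has a state space of pure parity $\chi(q)$.
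\end{prop}

\begin{proof}
We use the universal construction \cite{BHMV95}. Consider the linear category with the objects of $\Bord^+$, whose morphisms are spanned by bordisms with states of $\cV$ inserted on blue surfaces. Divide by the tensor ideal of all $f$ such that $\tau^+$ vanishes on the closure of $g\circ f$ for every $g$. Let $\cU$ be the completion of the quotient under sums and summands. It is a rigid symmetric monoidal category with $\End(\emptyset)=\kk$. Call an object \emph{trivial} if it is a finite direct sum of copies of $\emptyset$. Summands of trivial objects are trivial. By the gluing rule, a blue surface $\Sigma$ is trivial and $\cU(\emptyset,\Sigma)=\cV(\Sigma)$.

We claim that every surface $\Sigma$ of charge zero is trivial. The green lines in $\Sigma\times[0,1]$ can be grouped into pairs of the same type and opposite directions. For one pair, take a half-ball around a segment of each line, and tube it to a blue line. This is a filling of a surface with four green points. By Lemma \ref{lem:reconnect} we may replace it by a filling with the other matching, without changing the morphism in $\cU$. Do this for all pairs. Then $\id_\Sigma$ is represented by a bordism in which no green line joins the source to the target. Take a regular neighbourhood of the source together with the green arcs attached to it. Its frontier is a blue slice. So $\id_\Sigma$ factors through a trivial object, and the claim follows.

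For any surface $\Sigma$, the object $\Sigma\sqcup\ol\Sigma$ is therefore trivial. In particular $\End(\Sigma)$ is finite-dimensional. Let $X$ be an indecomposable summand of $\Sigma$. Then $X\ot X^*$ is a sum of $m\geq1$ copies of $\emptyset$. The functor $\cU(\emptyset,-)$ is monoidal on trivial objects, so
\[
\End(X)\ot\End(X^*)\cong\End(X\ot X^*)\cong\mathrm{Mat}_m(\kk)\,.
\]
The left side is a local algebra. Hence $m=1$ and $X$ is invertible. If $X$ and $X'$ are two such objects of equal charge, then $X'\ot X^*$ is trivial and invertible, so $X\cong X'$. There are no non-zero morphisms between objects of different charge.

Thus $\cU$ is semisimple, and its simple objects are invertible and are indexed by a subgroup $L\subset\bZ^r$. Such a category has a symmetric monoidal functor to $\sVect_\kk$, by an elementary case of Deligne's theorem \cite{Del02}. On trivial objects this functor is $\cU(\emptyset,-)$. Composing with $\Bord^+\to\cU$ gives $\cV^+$, and $\chi$ records the parities of the invertible objects.
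\end{proof}

\begin{lemma}\label{lem:plus-simple}
In $\cV^+$, boundary connected sums of non-zero states are non-zero.
\end{lemma}

\begin{proof}
For $j=1,2$ let $v_j\in\cV^+(\Sigma_j)$ be non-zero, with $\Sigma_j$ connected, and let $K_j\subset\partial\Sigma_j$ be the interval where the strip is attached. Choose $u_j\in\cV^+(\ol\Sigma_j)$ pairing non-trivially with $v_j$. In the cylinder which computes this pairing, remove a neighbourhood of an arc running from the free boundary just above $K_j$ to a blue line. The frontier $F_j$ is a blue annulus. What remains is a bordism $\Sigma_j\to F_j$ with $u_j$ inserted. It sends $v_j$ to a non-zero state $v_j'\in\cV(F_j)$, because filling in $F_j$ recovers the pairing.

The free boundary of this bordism contains a rectangle without lines, which joins $K_j$ to an interval in $\partial F_j$. Joining the two bordisms along these rectangles gives a bordism which sends $v_1\bsum v_2$ to $\pm\,v_1'\bsum v_2'$. The latter is non-zero, since $\cV$ is simple.
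\end{proof}

The superdimension of $\cV^+(\Sigma)$ is $\tau^+(\Sigma\times\bS^1)$. Replacing $z_i$ by $-z_i$ multiplies it by $(-1)^{q_i}$, where $q$ is the charge of $\Sigma$. So this change leaves $L$ fixed and adds the $i$-th coordinate to $\chi$. Hence
\begin{equation}\label{eq:epsilon}
A=\bZ^r/L\,,\qquad\varepsilon=[\chi]\in\operatorname{coker}\big(\Hom(\bZ^r,\bZ/2)\to\Hom(L,\bZ/2)\big)=\Ext(A,\bZ/2)
\end{equation}
depend only on $\cV$. If $\varepsilon=0$, we choose the signs so that $\chi=0$. Then $\cV^+$ takes values in $\Vect_\kk$.

\section{Reconstruction of the state sum}\label{sec:class}

\subsection{Collars span the state spaces}

A \emph{word} is a sequence of signed blue and green points on an interval. For a surface $Q$ with two legs, let $Q_w$ be $Q$ with the word $w$ placed on the first leg and the dual word $\ol w$ on the second. Attaching a strip whose free side carries the lines $w$ gives a map
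\[
s_w\colon\cV^+(Q_w)\longrightarrow\cV^+(Q\cup\text{strip})\,.
\]

\begin{lemma}\label{lem:complete}
For each blue surface $Q$ with two legs, the images of the maps $s_w$ span $\fS[Q]$.
\end{lemma}

\begin{proof}
The maps $s_w$ are natural in $Q$, so their images span a subobject $\fS^+\subset\fS$. It suffices to show that $\fS^+$ lies in none of the maximal subobjects, that is, $z_i(\fS^+)\ne0$ for all $i$.

Since $z_i\neq0$, some closed bordism with $z_i$ inserted along an arc has non-zero value. Drilling out the arc gives a bordism with a green loop of type $i$ on which $\tau^+$ is non-zero. Hence a half-ball around a green segment, tubed to a blue line, defines a non-zero state $v$. Attach a cup next to the green segment. By Lemma \ref{lem:plus-simple}, $v\bsum\mathrm{cup}\ne0$. This state factors through the disc $\Delta$ with boundary word $g\,\ell\,\ol\ell\,\ol g$, where $g$ is green of type $i$ and $\ell$ is blue. So $\cV^+(\Delta)\neq0$. As $\Delta$ has charge zero,
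\[
\tau^+(\Delta\times\bS^1)=\dim\cV^+(\Delta)\ne0\,.
\]

Attach the $2$-handle along the loop $\ol g\times\bS^1$. The solid torus becomes a ball with three parallel loops $g,\ell,\ol\ell$ around its equator, and $z_i$ is inserted along the axis. Take a collar of an annulus containing the three loops. To make its frontier a slice, push a finger of the outer blue loop out of the annulus. The axis is isotopic to a spanning arc $\alpha$ of this slice. The state $x$ defined by the collar lies in $\fS^+$ with respect to $\alpha$. By Lemma \ref{lem:insert}, the number above is a linear form applied to $(z_i)_\alpha x$. So $z_i(\fS^+)\neq0$.
\end{proof}

\begin{lemma}\label{lem:cut}
There is a finite set $W$ of words, each containing a blue point, with the following property. Let $\Sigma\in\Bord^+$, and let $\alpha\subset\Sigma$ be a properly embedded arc with one end next to a blue point. Then $\cV^+(\Sigma)$ is spanned by the images of $s_w\colon\cV^+((\Sigma_\alpha)_w)\to\cV^+(\Sigma)$ for $w\in W$.
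\end{lemma}

\begin{proof}
Let $D$ be the state on the annulus given by a $2$-handle with a blue arc on one of its two free discs. By Lemma \ref{lem:complete}, $D$ is a finite sum $\sum_ws_w(c_w)$, where each $c_w$ is a state on a disc. In other words, $D$ is a sum of collars, each with a loop $w$ and one coupon $c_w$. Pushing a finger of the blue line across the strip, we may assume that each $w$ contains a blue point. The spanning arc can end in either gap between the two marked points. Let $W$ contain the words for both choices.

Regard a neighbourhood of $\alpha\times\{\frac12\}$ in $\Sigma\times[0,1]$ as a $2$-handle. Push a finger of the neighbouring blue line onto it from below, and replace it by $\sum_ws_w(c_w)$. In each summand we obtain the cylinder with a tunnel drilled out, and a loop $w$ around the tunnel. Place the coupon in the lower half. Then the slice at height $\frac12$ is $(\Sigma_\alpha)_w$, and the upper half is $s_w$. So the identity of $\cV^+(\Sigma)$ is a sum of maps which factor through the $s_w$.
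\end{proof}

\begin{cor}\label{cor:collar}
For connected $\Sigma$, the space $\cV^+(\Sigma)$ is spanned by collars of graphs with one coupon. The edges are words, and the coupon is a state on a disc.
\end{cor}

\begin{proof}
We can cut $\Sigma$ into a disc along arcs, each of which has one end next to a fixed blue point. Apply Lemma \ref{lem:cut} to them in turn, starting with the arc furthest from that point.
\end{proof}

\subsection{The category of lines}

Let $\cQ$ be the supercategory whose objects are the words containing a blue point, and in which $\Hom(w,w')$ is the value of $\cV^+$ on the disc with boundary word $\ol w\,w'$. The tensor product is concatenation. If $\chi\neq0$, we adjoin parity shifts of objects. We then complete under direct sums and even summands. As before, the ball defines a trace $\mtr$. Let $P\in\cQ$ be the word with one positive blue point.

\begin{prop}\label{prop:C}
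The category $\cQ$ is the projective ideal of a spherical finite tensor supercategory $\cC$, and $\mtr$ is a non-zero modified trace. If $\chi=0$, then $\cC$ is an ordinary category. The group $A$ is finite.
\end{prop}

\begin{proof}
We apply Proposition \ref{prop:algebra} to the even morphisms of $\cQ$. The isomorphisms \eqref{eq:CY} and \eqref{eq:bend} hold for the same reasons as before. The presheaf $\one$ is simple by \eqref{eq:ann} and Lemma \ref{lem:plus-simple}.

The evaluation $P\ot\ol P\to\one$ is non-zero, hence surjective. By \eqref{eq:bend}, each word $X$ is therefore a summand of $Y=P\ot\ol P\ot X$. Apply Lemma \ref{lem:cut} to the disc underlying $\End(Y)$ and the arc which separates source from target. It shows that $\id_Y$ factors through a direct sum of words in the finite set $W$. So $\cQ$ has finitely many indecomposables, and it is the projective ideal of a finite tensor category $\cC$. The odd morphisms of $\cC$ are defined by means of the parity shift.

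Rotation of discs gives a pivotal structure on $\cQ$, which extends to $\cC$ since the double dual is exact. By \eqref{eq:CY} we have $\cC(\one,X)\cong\cC(X,\one)^*$ for projective $X$, so $\cC$ is unimodular. The left and right partial trace properties of $\mtr$ over a projective object are isotopies on the $2$-sphere. For an arbitrary object $Z$, choose a projective cover $Z'\to Z$. It splits after tensoring with a projective object, so the properties for $Z$ follow from those for $Z'$ by cyclicity. Thus $\cC$ is spherical.

Finally, let $g$ be green of type $i$. The word $g\,\ell$ is non-zero, because $\cV^+(\Delta)\neq0$ in the proof of Lemma \ref{lem:complete}. So all its tensor powers are non-zero, and two of them have a common summand. Hence $L$ contains a non-zero multiple of the $i$-th basis vector, and $A$ is finite.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

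By Proposition \ref{prop:easy}, it remains to show that $\cV$ is the state-sum theory of the triple $(\cC,\mtr,P)$ in Proposition \ref{prop:C}.

We can evaluate $\cV^+$ on bordisms with a projective $\cC$-graph on the free boundary. To do so, write each edge colour as a summand of a sum of words, remove a half-ball around each coupon, and insert its label as a state. The relations of $\cC$ hold in discs, because composition and tensor product were defined by $\cV^+$. By Corollary \ref{cor:collar}, collars of projective graphs span the state spaces. We now check that $\cV^+$ obeys the three rules of Section \ref{sec:RW}.

Rule (R3) is the definition of $\mtr$. The state space of a disc with boundary colour $X$ is $\cC(\one,X)$, and its duality pairing is given by $\mtr$. So (R2) is the gluing axiom of $\cV^+$ along a disc.

For (R1), let $F$ be the annulus with two points coloured $Y$ and $\ol Y$ on one boundary circle. Let $D_Y\in\cV^+(F)$ be the $2$-handle with a $Y$-coloured arc on one free disc. For even $c\in\End(Y\ot G)$, let $[c]\in\cV^+(F)$ be the collar with a $G$-coloured loop, tied to the $Y$-coloured edge by $c$. We claim that
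\begin{equation}\label{eq:handle}
[c]=D_Y\quad\Longleftrightarrow\quad c\text{ is chromatic}\,.
\end{equation}
The dual of $\cV^+(F)$ is spanned by collars on $\ol F$ with one projective loop $X$ and one coupon $f\in\End(Y\ot X)$. Pairing such a collar with $D_Y$ gives a ball, whose value is $\mtr(f)$. Pairing it with $[c]$ gives a solid torus, with a meridian disc which meets the loops $G$ and $X$. By (R2) and (R3), its value is $\mtr(f\circ e)$, where $e$ is the left side of \eqref{eq:chromatic}. Since $\mtr$ is non-degenerate, the two values agree for all $f$ exactly if $e=\id$. This proves \eqref{eq:handle}.

The state $D_Y$ is an even linear combination of collars, and each projective object is a summand of a sum of copies of $G$. So $D_Y=[c]$ for some $c$. Thus chromatic maps exist in the super case too, and by \eqref{eq:handle} any of them may replace a $2$-handle. This is (R1), and part (1) of the theorem follows.

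If $\varepsilon=0$, we have arranged $\chi=0$ after \eqref{eq:epsilon}. Then $\cC$ is an ordinary spherical finite tensor category, and both $\cV$ and $\cV_{\cC,P}$ are state-sum theories of $(\cC,\mtr,P)$. In both, the state space of $\Sigma$ is the span of the projective graphs on $\Sigma$, divided by the radical of the pairing with the graphs on $\ol\Sigma$. In both, this pairing and the matrix elements of bordisms are given by $\tau_\cC$. Hence the identity on graphs induces a monoidal natural isomorphism $\cV\cong\cV_{\cC,P}$. This proves part (2). \qed

\begin{remark}
The green lines are only needed to prove Lemma \ref{lem:complete}. If the maps $s_w$ for blue words already span $\fS$, then this section applies to $\cV$ itself. In that case $\cV\cong\cV_{\cC,P}$ for an ordinary category $\cC$, and every indecomposable projective object is a summand of a word in $P$ and $P^*$. A triple $(\cC,\mtr,P)$ with this property is determined by $\cV$ up to equivalence, since $\Proj_\cC$ and $\mtr$ can be read off from the state spaces of discs.
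\end{remark}

\end{document}
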